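\documentclass[10pt,letterpaper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SU{SU}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\PGL{PGL}
\DeclareMathOperator\Nrd{Nrd}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\diag{diag}
\newcommand\Un{\mathrm U}
\newcommand\F{\mathbb F}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\OO{\mathcal O}
\newcommand\PP{\mathfrak P}
\newcommand\pp{\mathfrak p}
\newcommand\inv{^{-1}}
\newcommand\twoA{{}^2\!A_{2m}}

\begin{document}
\title{Commutators in simple groups over local and global fields}
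\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be a simply connected, absolutely almost simple algebraic group, isotropic over a field $k$, and let $Z$ be the center of $G(k)$. If $k$ is a local field, or if $k$ is infinite and $G$ is quasi-split, then $G(k)/Z$ is a simple group \cite{tits_simple,gille}. Ore's question therefore makes sense for it: is each of its elements a commutator?

Put $[a,b]=aba\inv b\inv$, and let $c(G)$ be the least integer $c$ such that every element of $G(k)/Z$ is a product of $c$ commutators. The question is whether $c(G)=1$.

The answer is yes for finite simple groups \cite{eg,lost}, over algebraically closed fields \cite{ree}, and for split groups over infinite fields \cite{thompson,eg}. The analogous statement holds for compact Lie groups \cite{goto}, and Djokovi\'c conjectured it for real simple Lie groups \cite{djokovic}. For non-split groups over non-archimedean local fields the question appears to have remained open. See \cite{gkp} for a survey, and \cite{agks} for compact $p$-adic groups. We show that over these fields the answer is no, even for unramified groups of arbitrarily large rank.

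From now on local fields are non-archimedean, of any characteristic, and $q$ is the order of the residue field. For quasi-split $G$ let $W$ be the Weyl group of a maximal $k$-torus in a Borel $k$-subgroup. An element of $W$ is \emph{elliptic} if $1$ is not among its eigenvalues in the reflection representation.

\begin{thmA}
Suppose that $k$ is a global field and $G$ is quasi-split, or that $k$ is a local field with $q$ odd and $G$ is unramified. Then
$$
c(G)=\begin{cases}2&\text{if $G$ is of type $\twoA$},\\ 1&\text{otherwise}.\end{cases}
$$
Equivalently, $c(G)=1$ if and only if $W(k)$ contains an elliptic element.
\end{thmA}

The counterexamples are easy to write down. Let $n\ge3$ and $p$ be odd, and take the hermitian form $\langle1,\dots,1,p\rangle$ of rank $n$ over the unramified quadratic extension of $\mathbb Q_p$. Then $\diag(1,-1,\dots,-1)$ is not a commutator in the simple group $\SU_n/Z$. Infinite simple groups containing non-commutators have been known for some time \cite{barge_ghys}, but we know of no earlier example among the groups $G(k)/Z$ with $k$ a local field.

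The next two results give the two halves of Theorem A, and also cover groups which are not quasi-split.

\begin{thmB}
Every noncentral element of $G(k)$ is a commutator in each of the following cases.
\begin{enumerate}
\item $k$ is infinite, and $G$ is quasi-split and not of type $\twoA$.
\item $k$ is local and $G(k)=\SL_m(D)$, where $D$ is a central division algebra of degree $d$, and either $m\ge3$, or $m=2$ and $d$ is odd.
\item $k$ is local and $G$ is of exceptional type, including ${}^3D_4$ and ${}^6D_4$.
\end{enumerate}
\end{thmB}
Part (1) is a modest extension of the work of Ellers and Gordeev \cite{eg,ceg}, and may be known to experts. Products of commutators in general linear groups over division rings are studied in \cite{egorchenkova}.

\begin{thmC}
Suppose $k$ is local. Then $c(G)>1$ in each of the following cases.
\begin{enumerate}
\item $G=\SU(V)$, where $V$ is a non-hyperbolic hermitian space of dimension $n\ge3$ over the unramified quadratic extension of $k$, and either $nq$ is odd or $q\ge n^2$.
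\item $G=\SU_3$, for any quadratic extension of $k$, and $q$ is odd.
\item $G(k)=\SL_2(D)$, where $D$ has even degree and $q\equiv3\pmod4$.
\end{enumerate}
\end{thmC}
We do not determine $c(G)$ for all classical groups. For example, we leave open the non-quasi-split groups of types $B$, $C$ and $D$, and the ramified odd unitary groups in dimension $n>3$.

We use lifts of elliptic elements, which are treated by Adams and He \cite{adams_he}. Over an algebraically closed field the lifts of an elliptic element $w$ form a single conjugacy class, so one may compute with the canonical lift $\sigma(w)$ in the Tits group. The underlying fact is that $t\mapsto[t,\sigma(w)]$ maps the torus onto itself. Similar facts over $k$ enter the proof of Theorem B. In the quasi-split case the Tits lift of a suitable Coxeter element is rational, and we combine it with the Gauss decomposition, as in \cite{eg}. In a division algebra a uniformizer lifts a Coxeter element, and Hilbert's Theorem 90 takes the place of the conjugacy of lifts.

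The counterexamples come from two obstructions. In rank one, a character which is trivial on the relevant commutators $[t,n]$ can be turned into an obstruction on the Bruhat--Tits tree (Section \ref{s:rankone}). For unitary groups of any rank we use instead the discriminants of generalized eigenspaces (Section \ref{s:unitary}).

\section{The Tits group and the Gauss decomposition}
\label{s:tits}

Throughout the paper $k$ is infinite. The $k$-points of a connected reductive $k$-group are then Zariski dense.

Fix a maximal $k$-torus $T$ of $G$. Over a separable closure of $k$, choose opposite Borel subgroups $TU$ and $TU^-$, with simple roots $\Pi$, and a pinning. Each $\alpha\in\Pi$ gives a homomorphism $\SL_2\to G$. Let $x_\alpha(t)$ and $\sigma_\alpha$ be the images of
$\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
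The $\sigma_\alpha$ generate the Tits group. They satisfy the braid relations, so multiplying them along a reduced expression gives a well-defined lift $\sigma(w)$ of each Weyl group element $w$ (\cite{tits_group}, \cite[Section 2]{adams_he}).

Let $\omega_\alpha$ be the fundamental weight attached to $\alpha$, and let $\Delta_\alpha$ be the regular function on $G$ such that
$$
\Delta_\alpha(u^-tu)=\omega_\alpha(t)\qquad(u^-\in U^-,\ t\in T,\ u\in U).
$$
This is a matrix coefficient of the module of highest weight $\omega_\alpha$. Let $P_\alpha$ be the standard maximal parabolic subgroup omitting $\alpha$, and $L_\alpha$ its Levi factor. Then $\omega_\alpha$ extends to a character of $L_\alpha$, whose kernel is the derived group, and $\Delta_\alpha$ transforms by this character under left and right translation by $L_\alpha$. The set where $\Delta_\alpha\ne0$ is the big cell $U^-P_\alpha$. For $\alpha,\beta\in\Pi$ and $h\in G$ we have
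\begin{equation}
\label{e:minor}
\Delta_\alpha(x_\beta(t)h)=
\begin{cases}
\Delta_\alpha(h)+t\,\Delta_\alpha(\sigma_\alpha h)&\beta=\alpha,\\
\Delta_\alpha(h)&\beta\ne\alpha.
\end{cases}
\end{equation}

\begin{lemma}
\label{l:general}
Every noncentral element of $G(k)$ is $G(k)$-conjugate to an element $g$ satisfying $\Delta_\alpha(\sigma_\alpha g)\ne0$ for all $\alpha\in\Pi$.
\end{lemma}

\begin{proof}
Let $C$ be the conjugacy class of the element over $\bar k$. It is irreducible, and the $G(k)$-class is dense in it. So it suffices to show, for a single $\alpha$, that $h\mapsto\Delta_\alpha(\sigma_\alpha h)$ is not identically zero on $C$.

Suppose it is. By \eqref{e:minor} the restriction of $\Delta_\alpha$ to $C$ is invariant under conjugation by every $x_\alpha(t)$. It is also invariant under conjugation by $L_\alpha$, hence by $P_\alpha$. Therefore, if $h\in C$ and $\Delta_\alpha(h)\ne0$, then $\Delta_\alpha$ has no zero on $P_\alpha hP_\alpha$. This double coset contains some $\sigma(w)$, and $\Delta_\alpha(\sigma(w))\ne0$ forces $w\omega_\alpha=\omega_\alpha$. Thus $h\in P_\alpha$.

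Such elements $h$ form an open subset of $C$, which is nonempty because $C$ meets $TU$. Hence $C\subset P_\alpha$. So $C$ lies in a proper closed normal subgroup of $G$, and is central, a contradiction.
\end{proof}

The next lemma is the standard way to obtain commutators from a Gauss decomposition; compare \cite{eg}. If $L$ is a Levi subgroup of a reductive group $H$, call $t\in L$ \emph{$L$-regular} if it has no eigenvalue $1$ on $\Lie(H)/\Lie(L)$.

\begin{lemma}
\label{l:commutator}
Let $H$ be a connected reductive $k$-group, and let $LN$ and $LN^-$ be opposite parabolic $k$-subgroups with Levi factor $L$. Let $u\in N(k)$ and $u^-\in N^-(k)$.
\begin{enumerate}
\item Suppose $t\in L(k)$ is $L$-regular and $n\in H(k)$ normalizes $L$. Then there are $x\in N^-(k)$ and $y\in N(k)$ such that
$$u^-[t,n]u=[xtx\inv,\,ynx\inv].$$
\item If $l$ is a commutator in $L(k)$, then $u^-lu$ is a commutator in $H(k)$.
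\end{enumerate}
\end{lemma}

\begin{proof}
The groups $N$ and $N^-$ have central filtrations whose quotients are vector groups with linear $L$-action. Induction along these shows that, for any $L$-regular $s\in L(k)$, the coset $N(k)s$ is the $N(k)$-conjugacy class of $s$, and likewise for $N^-$. Both $t$ and $t'=nt\inv n\inv$ are $L$-regular. So $u^-t=xtx\inv$ and $t'u=yt'y\inv$ for suitable $x$ and $y$. Multiplying these gives (1).

For (2) write $l=[a,b]$, and choose a $k$-cocharacter $\mu$ with centralizer $L$. For all but finitely many $c\in k^\times$ the element $t=a\mu(c)$ is $L$-regular. Since $[t,b]=l$, part (1) applies.
\end{proof}

\section{Coxeter elements and quasi-split groups}
\label{s:coxeter}

In this section $G$ is quasi-split. We take $TU$ to be defined over $k$ and the pinning to be Galois stable.

Except in type $\twoA$, each Galois orbit in $\Pi$ consists of mutually orthogonal roots. In that situation, number the simple roots $\alpha_1,\dots,\alpha_r$ so that every orbit is an interval. Write $x_i,\sigma_i,\Delta_i$ for the objects attached to $\alpha_i$, and let $w=s_{\alpha_1}\cdots s_{\alpha_r}$. The $\sigma_i$ belonging to one orbit commute, so
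\begin{equation}
\label{e:cox}
\sigma(w)=\sigma_1\cdots\sigma_r\in G(k).
\end{equation}
The Coxeter element $w$ is elliptic. Hence $t\mapsto[t,\sigma(w)]$ is an isogeny of $T$, defined over $k$.

\begin{proof}[Proof of Theorem B(1)]
We may assume that $g$ is as in Lemma \ref{l:general}. The product of the simple root groups is an affine space $\mathbb A$ defined over $k$. The map
$$\xi(t_1,\dots,t_r)=x_1(t_1)\cdots x_r(t_r)$$
is a $k$-morphism from $\mathbb A$ to $U$, because the root groups in one orbit commute. Consider the rational $k$-map $\mathbb A\dashrightarrow T$ sending $a$ to the $T$-component of $\xi(a)g\in U^-TU$.

Put $g_i=x_{i+1}(t_{i+1})\cdots x_r(t_r)g$. By \eqref{e:minor}, the $i$-th coordinate of this map, with respect to the fundamental weights, is
$$
\Delta_i(g_i)+t_i\,\Delta_i(\sigma_ig_i).
$$
The coefficient of $t_i$ is a polynomial in $t_{i+1},\dots,t_r$, whose value at the origin is $\Delta_i(\sigma_ig)\ne0$. So one can solve rationally for $t_r,t_{r-1},\dots,t_1$ in turn, and the map is birational.

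Consequently there is a dense open $k$-subset $T'\subset T$ with the following property: for each $z\in T'(k)$, some conjugate $\xi(a)g\xi(a)\inv$ with $a\in\mathbb A(k)$ lies in $U^-(k)zU(k)$. Since $T(k)$ is dense in $T$ and $w$ is elliptic, there is a $T$-regular $t\in T(k)$ with $[t,\sigma(w)]\in T'$. Now apply Lemma \ref{l:commutator}(1) and \eqref{e:cox}.
\end{proof}

In type $\twoA$ the group $W(k)$ lies in the stabilizer of the middle letter in $W=S_{2m+1}$, so it has no elliptic element. Here we obtain a weaker conclusion, by a reduction to rank one in the manner of Tavgen' \cite{tavgen}.

\begin{proposition}
\label{p:two}
If $G$ is quasi-split of type $\twoA$, then each element of $G(k)$ is a product of two commutators.
\end{proposition}

\begin{proof}
In this proof we identify groups with their $k$-points. By density, every element is conjugate into $U^-TU$. By Lemma \ref{l:commutator}(2), every element of $U^-U$ is a commutator. So it is enough to show $T\subset U^-UU^-U$.

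Let $U_{\pm1},\dots,U_{\pm m}$ be the root groups of the simple relative roots and their negatives. Let $T_i$ be the intersection of $T$ with the rank one group generated by $U_{\pm i}$, so that $T=T_1\times\dots\times T_m$. We claim that
\begin{equation}
\label{e:rankone}
U_iU_{-i}\ \text{ meets }\ U_{-i}\,z\,U_i\quad\text{for every }z\in T_i.
\end{equation}
The rank one group is $\SL_2(E)$ or $\SU_3$, where $E/k$ is the quadratic splitting field, with automorphism $\tau$. In both cases we must find an element of $U_iU_{-i}$ with a prescribed upper left entry $\delta\in E^\times$. This is clear for $\SL_2(E)$. For $\SU_3$, defined by the antidiagonal form, use
$$
\begin{pmatrix}1&a&b\\0&1&-a^\tau\\0&0&1\end{pmatrix}
\begin{pmatrix}1&0&0\\0&1&0\\c&0&1\end{pmatrix},
\qquad b+b^\tau=-aa^\tau,\quad c+c^\tau=0.
$$
The upper left entry is $1+bc$. Choose $c\ne0$ of trace zero, and scale it by $k^\times$ so that $b=(\delta-1)/c$ has trace $0$ or $-1$. Then take $a=0$ or $1$. This proves \eqref{e:rankone}.

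Now suppose $xy=v^-z'v$, where $z'\in T_1\cdots T_{i-1}$, the elements $x,v$ lie in $\langle U_1,\dots,U_{i-1}\rangle$, and $y,v^-$ lie in $\langle U_{-1},\dots,U_{-(i-1)}\rangle$. Let $x'\in U_i$ and $y'\in U_{-i}$. Then $x'$ commutes with $v^-$ and $y'$ commutes with $v$, so
$$(x'x)(yy')=v^-z'\,(z'^{-1}x'z')\,y'\,v.$$
By \eqref{e:rankone} we can choose $x'$ and $y'$ so as to obtain a relation of the same form with $z'z$ in place of $z'$, for any given $z\in T_i$. By induction $UU^-$ meets $U^-zU$ for all $z\in T$, as required.
\end{proof}

\section{Division algebras}
\label{s:division}

Let $k$ be local, and let $D$ be a central division algebra over $k$ of degree $d\ge2$. Choose an unramified maximal subfield $K$, and a uniformizer $\pi$ of $D$ which normalizes $K$ and satisfies $\pi^d\in k$. Conjugation by $\pi$ is a generator $\phi$ of the Galois group of $K/k$. Thus $\pi$ lifts a Coxeter element of the Weyl group of the torus $K^\times\subset D^\times$.

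Write $\OO$ for the maximal order of $D$, $\PP=\pi\OO$, and $\F=\OO/\PP=\F_{q^d}$. A bar denotes reduction modulo $\PP$. Let $N$ be the norm from $K$ to $k$, and let $K^1$ and $\F^1$ be the groups of elements of norm one over $k$ and $\F_q$ respectively.

It is classical that each element of $\SL_1(D)$ is a product of two commutators in $D^\times$ (\cite{nakayama}, \cite[Section 1.4]{pr}). We need a version which controls the reduced norms.

\begin{lemma}
\label{l:division}
Every $\beta\in\SL_1(D)$ can be written $\beta=[s,a][r,b]$ with $a,b,r,s\in D^\times$, where $\Nrd(-rs)=1$ and $\Nrd(ab)$ is a unit. If $d$ is odd we can arrange that $\Nrd(ab)=1$.
\end{lemma}

\begin{proof}
Let $e=(d-1)/2$ if $d$ is odd, and $e=0$ otherwise. We first find a unit $y\in K$, an element $\theta\in K^1$, and $u\in1+\PP$ such that
\begin{equation}
\label{e:hensel}
\beta\omega=u\lambda u\inv,\qquad\text{where }\omega=\theta y^e\text{ and }\lambda=\omega\,\phi(y)y\inv.
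\end{equation}
By Hilbert's Theorem 90 we can choose $y$ with $\phi(\bar y)/\bar y=\bar\beta$. A coset of $\F^1$ has $1+q+\dots+q^{d-1}$ elements, which is more than the union of the proper subfields of $\F$ containing $\F_q$. So we can choose $\theta$ such that $\bar\lambda$ generates $\F$ over $\F_q$. Start with $u=1$. The error $\epsilon=\beta\omega(u\lambda u\inv)\inv$ then has reduced norm $1$ and lies in $1+\PP$.

Suppose $\epsilon\in1+\PP^j$. Identify $(1+\PP^j)/(1+\PP^{j+1})$ with $\F$ by $1+x\pi^j\mapsto\bar x$. A unit $\gamma$ acts on this quotient, by conjugation, as multiplication by $\bar\gamma/\phi^j(\bar\gamma)$.

If $d\nmid j$, replace $u$ by $vu$, where $v\in1+\PP^j$ has class $x\in\F$. The class of $\epsilon$ changes by $-(1-\bar\lambda/\phi^j(\bar\lambda))x$, and the coefficient of $x$ is nonzero.

If $d\mid j$, the class of $\epsilon$ has trace zero, since $\Nrd(\epsilon)=1$. Replace $y$ by $yv$, where $v\in K\cap(1+\PP^j)$ has class $x$. Units act trivially on the quotient, so the two factors $v^e$ cancel, and the class of $\epsilon$ changes by $x-\phi(x)$. Every element of trace zero has this form.

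In both cases we can move $\epsilon$ into $1+\PP^{j+1}$. Passing to the limit gives \eqref{e:hensel}.

Put $y_1=y\,\phi\inv(\omega)$. Then $\lambda=\phi(y_1)y_1\inv\cdot\phi\inv(\omega)$. So for any $c\in K^\times$
$$
\beta=[u\pi cu\inv,\,uy_1u\inv]\cdot[u\pi\inv,\,\omega].
$$
Call these four entries $s,a,r,b$. We have $\Nrd(-rs)=(-1)^d\Nrd(u)N(c)$. This equals $1$ for suitable $c$, since every unit of $k$ is a norm from $K$. Also $\Nrd(ab)=N(y)^{1+2e}$, which is a unit. For odd $d$ it equals $N(y)^d$, and we divide $a$ by the central element $N(y)$.
\end{proof}

\begin{proposition}
\label{p:SL2}
Every noncentral $g\in\SL_2(D)$ has the form $[A,B]$ with $A\in\GL_2(D)$, $B\in\SL_2(D)$, and $\Nrd(A)$ a unit. If $d$ is odd we can take $A\in\SL_2(D)$.
\end{proposition}

\begin{proof}
The statement is invariant under conjugation by $\GL_2(D)$. Since $g$ is noncentral there is a vector $v$ with $gv\notin vD$.  In the basis $v,gv$ we have
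$g=\left(\begin{smallmatrix}0&-\beta\\1&\alpha\end{smallmatrix}\right)$, with $\Nrd(\beta)=1$. For any $x\in D^\times$,
\begin{equation}
\label{e:companion}
\begin{pmatrix}1&x\\0&1\end{pmatrix}g\begin{pmatrix}1&-x\\0&1\end{pmatrix}
=\begin{pmatrix}1&0\\x\inv&1\end{pmatrix}
\begin{pmatrix}x&0\\0&x\inv\beta\end{pmatrix}
\begin{pmatrix}1&*\\0&1\end{pmatrix}.
\end{equation}
Let $t=\diag(a,b)$, and let $n=\left(\begin{smallmatrix}0&r\\s&0\end{smallmatrix}\right)$ be a lift of the nontrivial Weyl group element. Then $\Nrd(n)=\Nrd(-rs)$, and
$$[t,n]=\diag(arb\inv r\inv,\ bsa\inv s\inv).$$
The product of the two diagonal entries is conjugate to $[s,a\inv][r,b\inv]$. By Lemma \ref{l:division}, followed by a simultaneous conjugation of $a,b,r,s$, we can make this product equal to $\beta$, with $\Nrd(n)=1$ and $\Nrd(t)$ a unit, equal to $1$ if $d$ is odd.

Replacing $(a,b)$ by $(ca,c\inv b)$ with $c\in k^\times$ changes neither the product nor $\Nrd(t)$. So we may assume that $t$ is regular for the diagonal Levi subgroup. Take $x=arb\inv r\inv$ in \eqref{e:companion} and apply Lemma \ref{l:commutator}(1).
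\end{proof}

\begin{proof}[Proof of Theorem B(2)]
The case $d=1$ is part of Theorem B(1), and the case $m=2$ is Proposition \ref{p:SL2}. Let $m\ge3$ and let $g\in\SL_m(D)$ be noncentral. After conjugating by $\GL_m(D)$ we may assume $ge_1=e_1+e_2$. Then $g=u^-\diag(1,l)u$, where $u^-$ and $u$ are block unitriangular and $l\in\SL_{m-1}(D)$ has entries
$$l_{ij}=g_{ij}-g_{i1}g_{1j}\qquad(i,j\ge2).$$
If $l$ is central, then $l_{23}=0$ and $g_{33}=l_{33}\ne0$. Replacing the basis vector $e_3$ by $e_3+e_1$ then preserves the first column of $g$ and changes $l_{23}$ to $g_{33}$. So we may assume $l$ is noncentral.

By Lemma \ref{l:commutator}(2) it suffices to show that $\diag(1,l)$ is a commutator in the block diagonal subgroup of $\SL_m(D)$. For $m>3$ this holds by induction. For $m=3$ write $l=[A,B]$ as in Proposition \ref{p:SL2}, and choose $c\in K^\times$ with $N(c)=\Nrd(A)\inv$. Then $\diag(1,l)=[\diag(c,A),\diag(1,B)]$.
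\end{proof}

\section{Theorem B: Exceptional cases}

Take $T$ and $U$ inside a minimal parabolic $k$-subgroup, so that $\Pi$ is the set of vertices of the Tits index of $G$ \cite{tits_class}.

\begin{lemma}
\label{l:descent}
Suppose $G$ is of inner type, and $\alpha\in\Pi$ is a circled vertex all of whose neighbors are circled. Assume $\Pi\setminus\{\alpha\}$ is connected and contains a vertex $\beta$ not adjacent to $\alpha$. Let $H$ be the derived group of $L_\alpha$. If every noncentral element of $H(k)$ is a commutator in $H(k)$, then the same is true of $G(k)$.
\end{lemma}

\begin{proof}
The Galois group acts on the roots through the Weyl group of the anisotropic kernel, and so fixes $\alpha$. Thus we may take $x_\alpha$ to be defined over $k$. The group $P_\alpha$ and the function $\Delta_\alpha$ are defined over $k$ as well.

Let $g$ be as in Lemma \ref{l:general}. By \eqref{e:minor} there is $t\in k$ such that $g'=x_\alpha(t)gx_\alpha(-t)$ satisfies $\Delta_\alpha(g')=1$. Then $g'=u^-lu$, where $l\in H(k)$, and $u,u^-$ are $k$-points of the unipotent radicals of $P_\alpha$ and its opposite. The element $\sigma_\beta$ normalizes these radicals and commutes with $x_\alpha(t)$. Therefore
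$$
\Delta_\beta(\sigma_\beta l)=\Delta_\beta(\sigma_\beta g')=\Delta_\beta(\sigma_\beta g)\ne0.
$$
Since $\Delta_\beta$ vanishes on $\sigma_\beta T$, the element $l$ is not central in $H$. Now use Lemma \ref{l:commutator}(2).
\end{proof}

Over a local field, all exceptional groups are quasi-split apart from two inner forms \cite{tits_class,tits_local}. The quasi-split groups are covered by Theorem B(1). For the other two we use the Bourbaki numbering.

\medskip\noindent
{\bf Type ${}^1E_{6,2}^{16}$.} The circled vertices are $\alpha_2$ and $\alpha_4$. Apply Lemma \ref{l:descent} with $\alpha=\alpha_2$. Then $H(k)=\SL_2(D)$ with $D$ of degree $3$, and Theorem B(2) applies.

\medskip\noindent
{\bf Type $E_{7,4}^{9}$.} The circled vertices are $\alpha_1,\alpha_3,\alpha_4,\alpha_6$. Apply Lemma \ref{l:descent} with $\alpha=\alpha_1$, and then to the resulting group of type $D_6$ with $\alpha=\alpha_3$. We arrive at $\SL_3(D)$ with $D$ of degree $2$, and again Theorem B(2) applies.

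\medskip
This proves Theorem B(3).

\section{Groups of rank one}
\label{s:rankone}

Let $k$ be local, of residue characteristic $p$, and suppose $G$ has $k$-rank one. We use the standard properties of the action of $G(k)$ on its Bruhat--Tits tree \cite{tits_local}. Fix an apartment, with an orientation, and a vertex $x$ on it. Let $G_x$ be the stabilizer of $x$ in $G(k)$. The elements which act on the apartment by translations form the group $L$ of $k$-points of a minimal Levi subgroup. Put $L_0=L\cap G_x$. This is a normal subgroup of $L$, and $L/L_0\simeq\Z$.

\begin{proposition}
\label{p:tree}
Let $\psi:G_x\to\C^\times$ be a continuous character of order prime to $p$, whose restriction to $L_0$ is invariant under conjugation by $L$. Suppose $g\in G_x$ fixes no edge, and $\psi(g)\ne1$. Then $g$ is not a commutator in $G(k)$.
\end{proposition}

\begin{proof}
By the invariance, $\psi|_{L_0}$ extends to a character $\Psi$ of $L$. Let $L^+$ be the set of elements of $L$ which translate by a positive amount. For $l\in L^+$, the group $G_x\cap l\inv G_xl$ contains $L_0$ and fixes an edge of the apartment. So it is the product of $L_0$ and a normal pro-$p$ subgroup. Since $\psi$ is trivial on pro-$p$ groups, $\psi(lhl\inv)=\psi(h)$ for all $h$ in this group. Moreover two elements of $L^+$ in the same $G_x$-double coset differ by an element of $L_0$. It follows that
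\begin{equation}
\label{e:Phi}
\Phi(h_1lh_2)=\psi(h_1h_2)\Psi(l)\qquad(h_1,h_2\in G_x,\ l\in L^+)
\end{equation}
is a well-defined function on $G_xL^+G_x$.

Suppose $g=[a,b]$. If $a$, $b$ and $ab$ each fix a vertex, then they have a common fixed vertex \cite[I.6.5]{serre}. This vertex is fixed by $g$, so it is $x$, and we get the contradiction $\psi(g)=1$. Since $[ab,b]=g$ and $[b,a]=g\inv$, we may therefore assume that $a$ is hyperbolic, after replacing $g$ by $g\inv$ if necessary. Put
$$a'=bab\inv=g\inv a.$$

The elements $a$ and $a'$ have the same translation length, and they move $x$ by the same distance. So $x$ is equidistant from their axes. Suppose this distance is positive. Then the geodesics from $x$ to $ax$ and to $a\inv x$ begin with a common edge $\varepsilon$. The geodesics from $x$ to $a'x=g\inv ax$ and to $a'^{-1}x=a\inv x$ also begin with a common edge. This says $g\inv\varepsilon=\varepsilon$, which is excluded. Hence both axes pass through $x$.

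The group $G_x$ is transitive on the oriented apartments through $x$. So $a$ and $a'$ are $G_x$-conjugate to elements $l,l'\in L^+$. These are conjugate in $G(k)$. A conjugating element preserves their common oriented axis, and therefore lies in $L$. By \eqref{e:Phi},
$$
\Phi(a)=\Psi(l)=\Psi(l')=\Phi(a')=\psi(g)\inv\Phi(a).
$$
This contradicts $\psi(g)\ne1$.
\end{proof}

\begin{remark}
The normalizer of the apartment is generated by $L$ and a lift in $G_x$ of the reflection at $x$. So $\psi$ is trivial on $[t,n]$ whenever $t\in L_0$ and $n$ lifts an element of the affine Weyl group. These are commutators of the kind used in Sections \ref{s:coxeter} and \ref{s:division}. Note also that the hypotheses on $g$ define an open set. When they can be met, the commutators are not even dense in $G(k)$.
\end{remark}

The center $Z$ acts trivially on the tree. So if $\psi$ is trivial on $Z$, the proposition applies to every element of $gZ$, and $c(G)>1$. We now apply this to two families, with $q$ odd.

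\medskip\noindent
{\bf Ramified $\SU_3$.} Use the antidiagonal hermitian form, and let $G_x$ be the stabilizer of the standard lattice. Reduction maps $G_x$ onto $\SO_3(\F_q)\simeq\PGL_2(\F_q)$, and the edges at $x$ correspond to the points of $\mathbb P^1(\F_q)$. Let $\psi$ be the quadratic character of $\PGL_2(\F_q)$. It is trivial on $Z$, which has odd order, and the invariance condition holds because $L$ is abelian. Choose $g$ whose reduction generates a nonsplit torus. Then $g$ fixes no edge, and $\psi(g)=-1$.

This proves Theorem C(2) for ramified extensions. The unramified case is contained in Theorem C(1).

\medskip\noindent
{\bf $\SL_2(D)$, with $d$ even.} We use the notation of Section \ref{s:division}. Let $G_x=\SL_2(D)\cap\GL_2(\OO)$. Reduction maps $G_x$ onto the subgroup of $\GL_2(\F)$ defined by $\det\in\F^1$, and the edges at $x$ correspond to the points of $\mathbb P^1(\F)$. The cyclic group $\F^1$ has even order. Let $\psi$ be its quadratic character, composed with the determinant.

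The group $L$ is generated by $L_0$ and $\diag(\pi,\pi\inv)$. Conjugation by this element multiplies the determinant of the reduction of $\diag(y_1,y_2)\in L_0$ by $\phi(z)/z$, where $z=\bar y_1/\phi\inv(\bar y_2)$. Now $\bar y_1\bar y_2$ lies in $\F^1=(\F^\times)^{q-1}$, so it is a square in $\F$. Hence so is $z$, and $\phi(z)/z$ is a square in $\F^1$. This is the required invariance.

Every element of $\F^\times$ is the determinant of a matrix with irreducible characteristic polynomial. So there is $g\in G_x$ which fixes no edge and has $\psi(g)=-1$. Thus, for odd $q$, the restriction on $d$ in Theorem B(2) cannot be removed.

Finally suppose $q\equiv3\pmod4$. The reduction of a central element has determinant $\bar\zeta^{\,2}$ for some $\bar\zeta\in\F_q^\times$, and this has odd order. So $\psi$ is trivial on $Z$, and Theorem C(3) follows.

\section{Unitary groups}
\label{s:unitary}

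Let $k$ be local and let $E/k$ be the unramified quadratic extension, with residue field $\F_{q^2}$ and group $E^1$ of elements of norm one. Let $v$ be the normalized valuation of $E$, extended to an algebraic closure. A bar denotes reduction.

Let $V$ be a nondegenerate hermitian space over $E$ of dimension $n$, the form being linear in the first variable. For a nondegenerate subspace $V'$, let $\delta(V')\in\Z/2\Z$ be the parity of the valuation of a Gram determinant. This is additive in orthogonal sums, and zero on hyperbolic spaces. A space of even dimension is hyperbolic if and only if $\delta=0$.

Fix $e\in V$ with $\langle e,e\rangle=1$, and $\lambda\in E^1$ with $\bar\lambda\ne1$. Let $R\in\Un(V)$ be the quasi-reflection
$$
R(y)=y+(\lambda-1)\langle y,e\rangle e.
$$

Let $A\in\Un(V)$ have characteristic polynomial $f$. For a monic irreducible polynomial $\pp\ne X$ in $\F_{q^2}[X]$, let $f_\pp\in E[X]$ be the factor of $f$ whose roots are the units reducing to roots of $\pp$. Put $V_\pp(A)=\ker f_\pp(A)$. Call $\pp$ \emph{self-dual} if its set of roots is stable under $\alpha\mapsto\alpha^{-q}$.

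Since $A$ is unitary, the spaces $V_\pp(A)$ with $\pp$ self-dual are nondegenerate and mutually orthogonal. The remaining primary components are isotropic and are paired with one another, so their sum is hyperbolic. Setting $\delta_\pp(A)=\delta(V_\pp(A))$, we obtain
\begin{equation}
\label{e:sum}
\delta(V)=\sum_{\pp\text{ self-dual}}\delta_\pp(A).
\end{equation}
Also put
$$\ell(A)=\sum_a\min(v(a),0),$$
where $a$ runs over the roots of $f$ with multiplicity.

Both $\delta_\pp$ and $\ell$ are class functions on $\Un(V)$, and both are locally constant. For $\delta_\pp$ this holds because, by Hensel's lemma, the projection onto $V_\pp(A)$ depends continuously on $A$.

The invariants $\delta_\pp$ are residues in an equivariant Witt group, of the kind studied in \cite{bayer}. The computation in the next proof is familiar from the theory of hypergeometric groups \cite{beukers}.

\begin{lemma}
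\label{l:residue}
Let $A\in\Un(V)$ and $B=RA$. If $\ell(A)=\ell(B)$, then $\delta_\pp(A)=\delta_\pp(B)$ for every self-dual $\pp$.
\end{lemma}

\begin{proof}
Let $f$ and $h$ be the characteristic polynomials of $A$ and $B$. We first reduce to the case in which $f$ and $h$ are separable and coprime. These conditions define a Zariski open subset of the unitary group, which becomes $\GL_n$ over $E$. Each separability condition is clearly satisfiable. So is coprimality: if $R=\diag(\lambda,1,\dots,1)$ and $A$ is a cyclic permutation matrix, then $f=X^n-1$ and $h=X^n-\lambda$. So the subset is nonempty, and it meets every neighborhood of $A$ in $\Un(V)$. As all the invariants are locally constant, the reduction follows.

Let $a_1,\dots,a_n$ be the roots of $f$. There are scalars $\rho_j$ such that
$$\langle u(A)e,e\rangle=\sum_j\rho_ju(a_j)$$
for all Laurent polynomials $u$. Since $B-A$ has rank one,
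$$
h(X)=f(X)\Bigl(1-(\lambda-1)\sum_j\frac{\rho_ja_j}{X-a_j}\Bigr).
$$
Evaluating at $a_j$ gives
\begin{equation}
\label{e:rho}
h(a_j)=(1-\lambda)\,\rho_j\,a_j\,f'(a_j).
\end{equation}

Write $f=f_\pp f_2$ and $h=h_\pp h_2$, and number the roots so that those of $f_\pp$ are $a_1,\dots,a_s$. Let $e_\pp$ be the orthogonal projection of $e$ to $V_\pp(A)$. The Gram matrix of $e_\pp,Ae_\pp,\dots,A^{s-1}e_\pp$ has entries $\sum_{j\le s}\rho_ja_j^{\,i-i'}$. By the Vandermonde formula its determinant is
$$
\Gamma=\prod_{j\le s}\rho_j\cdot\prod_{j<j'\le s}(a_{j'}-a_j)(a_{j'}\inv-a_j\inv).
$$
The elements $1-\lambda$ and $a_1,\dots,a_s$ are units. So \eqref{e:rho} gives
$$
\begin{aligned}
v(\Gamma)&=\sum_{j\le s}\bigl(v(\rho_j)+v(f_\pp'(a_j))\bigr)\\
&=\sum_{j\le s}\bigl(v(h_\pp(a_j))+v(h_2(a_j))-v(f_2(a_j))\bigr).
\end{aligned}
$$
If $j\le s$ and $a$ is a root of $f_2$ or $h_2$, then $v(a_j-a)=\min(v(a),0)$. Hence $v(h_2(a_j))=\ell(B)$ and $v(f_2(a_j))=\ell(A)$. These terms cancel, leaving $v(\Gamma)=v(\Res(f_\pp,h_\pp))$.

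In particular $\Gamma\ne0$, so our vectors form a basis of $V_\pp(A)$, and
$$\delta_\pp(A)\equiv v(\Res(f_\pp,h_\pp))\pmod2.$$
Since $A=R\inv B$, the same argument with $\lambda\inv$ in place of $\lambda$ gives the same value for $\delta_\pp(B)$.
\end{proof}

\begin{proposition}
\label{p:unitary}
Assume $\delta(V)=1$. Let $\nu\in E^1$, and suppose that the order of $\bar\nu$ is even or greater than $n$. Then $\nu R$ is not a commutator in $\Un(V)$.
\end{proposition}

\begin{proof}
Suppose $\nu R=[a,b]$. Put $A=bab\inv$. Then $B=RA=\nu\inv a$ is conjugate to $\nu\inv A$, and so $\ell(B)=\ell(A)$.

The group $\langle\bar\nu\rangle$ permutes the self-dual polynomials, by multiplying their roots. By Lemma \ref{l:residue},
$$
\delta_\pp(A)=\delta_\pp(B)=\delta_\pp(\nu\inv A)=\delta_{\bar\nu\pp}(A).
$$
So the set $S=\{\pp\mid\delta_\pp(A)=1\}$ is stable under $\langle\bar\nu\rangle$. By \eqref{e:sum} it has odd cardinality.

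In particular $S$ is nonempty, so the reductions of the unit eigenvalues of $A$ include a full coset of $\langle\bar\nu\rangle$. Hence the order of $\bar\nu$ is at most $n$, and by hypothesis it is even.

A self-dual $\pp$ has odd degree. Indeed $\alpha\mapsto\alpha^{-q}$ is a permutation of its roots, whose square $\alpha\mapsto\alpha^{q^2}$ is a single cycle, and a cycle of even length is not a square. The stabilizer of $\pp$ in $\langle\bar\nu\rangle$ acts freely on the roots of $\pp$, so it has odd order. Therefore every orbit in $S$ has even cardinality. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem C(1)]
For $e\in V$ anisotropic, dividing the form by $\langle e,e\rangle$ does not change the group. We need a choice of $e$ for which the rescaled form has $\delta(V)=1$. If $n$ is even any $e$ will do, because $V$ is not hyperbolic. If $n$ is odd, take $e$ with $v(\langle e,e\rangle)\not\equiv\delta(V)\pmod 2$. This is possible because $V$ is isotropic, and so represents every element of $k$.

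We shall choose $\nu\in E^1$ and set $\lambda=\nu^{-n}$, so that $g=\nu R$ lies in $\SU(V)$. The center $Z$ consists of the $\zeta\in E^1$ with $\zeta^n=1$, and $\zeta g=(\zeta\nu)R$. By Proposition \ref{p:unitary} it is enough to arrange that $\bar\lambda\ne1$, and that the order of each $\bar\zeta\bar\nu$ is even or greater than $n$.

If $nq$ is odd take $\nu=-1$. Then $\lambda=-1$. Each $\bar\zeta$ has odd order, so $-\bar\zeta$ has even order. This is the example in the introduction.

If $q\ge n^2$ take $\nu$ such that $\bar\nu$ has order $q+1$. Then $(\bar\zeta\bar\nu)^n=\bar\lambda\inv$ has order at least $(q+1)/n>n$. So $\bar\lambda\ne1$, and $\bar\zeta\bar\nu$ has order greater than $n$.
\end{proof}

\section{Proof of Theorem A}

If $G$ is not of type $\twoA$, then $c(G)=1$ by Theorem B(1), and $W(k)$ contains the Coxeter element of \eqref{e:cox}.

Suppose $G$ is of type $\twoA$. We saw in Section \ref{s:coxeter} that $W(k)$ has no elliptic element, and $c(G)\le2$ by Proposition \ref{p:two}. We have $G=\SU(V)$, where $V$ is a hermitian space of dimension $n=2m+1$ over a separable quadratic extension $E/k$. It remains to show $c(G)>1$.

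\medskip\noindent
{\bf Local fields.} Here $E/k$ is unramified and $nq$ is odd, so Theorem C(1) applies.

\medskip\noindent
{\bf Global fields.} By the Chebotarev density theorem there is a finite place $v$ of $k$ which is inert in $E$ and whose residue field has order $q\ge n^2$. The conditions imposed on $e$ and $\nu$ in the proof of Theorem C(1), over the completion $k_v$, are open. Now $V$ is dense in its completion. Also $E^1$ is dense in $E_v^1$, since by Hilbert's Theorem 90 each element of $E_v^1$ is the quotient of an element of $E_v^\times$ by its conjugate. So we may take $e\in V$ and $\nu\in E^1$.

Then $g=\nu R$ lies in $G(k)$, and no element of $gZ$ is a commutator, even in $G(k_v)$. Hence $c(G)=2$, and Theorem A is proved.

\begin{thebibliography}{99}

\bibitem{adams_he} J.~Adams and X.~He, \emph{Lifting of elements of Weyl groups}, J. Algebra 485 (2017).

\bibitem{agks} N.~Avni, T.~Gelander, M.~Kassabov and A.~Shalev, \emph{Word values in $p$-adic and adelic groups}, Bull. London Math. Soc. 45 (2013).

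\bibitem{barge_ghys} J.~Barge and \'E.~Ghys, \emph{Cocycles d'Euler et de Maslov}, Math. Ann. 294 (1992).

\bibitem{bayer} E.~Bayer-Fluckiger and L.~Taelman, \emph{Automorphisms of even unimodular lattices and equivariant Witt groups}, J. Eur. Math. Soc. 22 (2020).

\bibitem{beukers} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem{ceg} V.~Chernousov, E.~W.~Ellers and N.~Gordeev, \emph{Gauss decomposition with prescribed semisimple part: short proof}, J. Algebra 229 (2000).

\bibitem{djokovic} D.~\v Z.~Djokovi\'c, \emph{On commutators in real semisimple Lie groups}, Osaka J. Math. 23 (1986).

\bibitem{egorchenkova} E.~Egorchenkova and N.~Gordeev, \emph{Products of commutators on a general linear group over a division algebra}, J. Math. Sci. 243 (2019).

\bibitem{eg} E.~W.~Ellers and N.~Gordeev, \emph{On the conjectures of J.~Thompson and O.~Ore}, Trans. Amer. Math. Soc. 350 (1998).

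\bibitem{gille} P.~Gille, \emph{Le probl\`eme de Kneser--Tits}, Ast\'erisque 326 (2009).

\bibitem{gkp} N.~Gordeev, B.~Kunyavski\u\i\ and E.~Plotkin, \emph{Geometry of word equations in simple algebraic groups over special fields}, Russian Math. Surveys 73 (2018); arXiv:1808.02303.

\bibitem{goto} M.~Got\^o, \emph{A theorem on compact semi-simple groups}, J. Math. Soc. Japan 1 (1949).

\bibitem{lost} M.~W.~Liebeck, E.~A.~O'Brien, A.~Shalev and P.~H.~Tiep, \emph{The Ore conjecture}, J. Eur. Math. Soc. 12 (2010).

\bibitem{nakayama} T.~Nakayama and Y.~Matsushima, \emph{\"Uber die multiplikative Gruppe einer $p$-adischen Divisionsalgebra}, Proc. Imp. Acad. Tokyo 19 (1943).

\bibitem{pr} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{ree} R.~Ree, \emph{Commutators in semi-simple algebraic groups}, Proc. Amer. Math. Soc. 15 (1964).

\bibitem{serre} J.-P.~Serre, \emph{Trees}, Springer, 1980.

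\bibitem{tavgen} O.~I.~Tavgen', \emph{Bounded generation of Chevalley groups over rings of algebraic $S$-integers}, Math. USSR-Izv. 36 (1991).

\bibitem{thompson} R.~C.~Thompson, \emph{Commutators in the special and general linear groups}, Trans. Amer. Math. Soc. 101 (1961).

\bibitem{tits_simple} J.~Tits, \emph{Algebraic and abstract simple groups}, Ann. of Math. 80 (1964).

\bibitem{tits_group} J.~Tits, \emph{Normalisateurs de tores I. Groupes de Coxeter \'etendus}, J. Algebra 4 (1966).

\bibitem{tits_class} J.~Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. 9, Amer. Math. Soc., 1966.

\bibitem{tits_local} J.~Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. 33, Part 1, Amer. Math. Soc., 1979.

\end{thebibliography}
\end{document}
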